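\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}

\newcommand{\on}{\operatorname}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ed}{\on{ed}}
\newcommand{\sh}{\on{sh}}
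\newcommand{\Ad}{\on{Ad}}
\newcommand{\gal}{\on{Gal}}
\newcommand{\aut}{\on{Aut}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\s}{\subseteq}

\title{Essential dimension and compatible systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The section conjecture suggests that the fundamental group of a variety should have essential dimension equal to the dimension of the variety. Bresciani proved a statement of this kind for abelian varieties. We prove one for the moduli space $\mc A_g$: over a finitely generated field of characteristic $0$, a symplectic compatible system of rank $2g$ and weight one, with level structure, depends on at most $g(g+1)/2$ parameters. More generally, a semisimple $l$-adic representation of rank $n$ with Frobenius polynomials defined over a number field $E$ has essential dimension at most $[E:\Q]\lfloor n^2/4\rfloor$ after a finite extension. The main tool is a version of the Corlette--Simpson theorem on quasi-projective fundamental groups for an arbitrary simple group.
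\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k\s K$ be fields finitely generated over $\Q$. A continuous homomorphism $\rho$ from $\gal(K)$ to a pro-finite group is a torsor over $K$. Its essential dimension $\ed_k\rho$ is the least transcendence degree over $k$ of a subfield to which this torsor descends.

Vistoli noticed that Grothendieck's section conjecture bounds this number for torsors under the fundamental group of a hyperbolic curve. Bresciani \cite{bre} proposed such bounds as tests for the conjecture, and proved them, for a continuous variant of $\ed$, in the case of tori and abelian varieties. The groups in these theorems are commutative. Here we treat the opposite case, in which the geometric monodromy is semisimple.

\subsection{The moduli space of abelian varieties}

In his letter to Faltings, Grothendieck suggested that the moduli spaces of polarized abelian varieties might be anabelian. Sections of their fundamental groups give representations with values in $\on{GSp}_{2g}(\hat\Z)$. One can take the $l$-adic components from unrelated abelian varieties, so there is no hope for a section conjecture, or for a bound on essential dimension, unless the components are required to be compatible.

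\begin{definition*}
A representation $\rho=(\rho_l)_l:\gal(K)\to\on{GSp}_{2g}(\hat\Z)$ is a \emph{compatible system of weight one} if there is a normal integral scheme $\mc V$ of finite type over $\Z$, with function field $K$, such that
\begin{itemize}
\item each $\rho_l$ is unramified on $\mc V[1/l]$;
\item at each closed point $x$ of $\mc V[1/l]$, the characteristic polynomial of Frobenius has rational coefficients, does not depend on $l$, and has roots of absolute value $|k(x)|^{1/2}$.
\end{itemize}
\end{definition*}

Under suitable conditions of $p$-adic Hodge theory, such systems are expected to come from abelian varieties; see \cite{pvz} for number fields and \cite{st} for $g=1$. Their essential dimension should then be at most $\dim\mc A_g$. We prove this unconditionally.

\begin{TA}[\ref{siegel}]
Let $\rho:\gal(K)\to\on{GSp}_{2g}(\hat\Z)$ be a compatible system of weight one which is trivial modulo some $N\ge3$. Then
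\[\ed_k\rho\le\frac{g(g+1)}2=\dim\mc A_g.\]
Equality holds at the generic point of $\mc A_{g,N}$.
\end{TA}

\subsection{Representations with a given trace field}

Theorem A follows from a statement about a single prime. Let $E\s\Qb_l$ be a number field. We call $\rho:\gal(K)\to\on{GL}_n(\Qb_l)$ \emph{$E$-rational} if it is unramified on $\mc V[1/l]$ for some model $\mc V$ as above and its Frobenius polynomials lie in $E[t]$. Its \emph{geometric monodromy group} is the Zariski closure of $\rho(\gal(K\bar k))$.

For a group $H$ with semisimple Lie algebra, let $\alpha(H)$ be the largest dimension of an abelian subalgebra. This number is additive in products and monotone under inclusions. Malcev \cite{mal} computed it:
\[\alpha(\on{SL}_n)=\Big\lfloor\frac{n^2}4\Big\rfloor,\quad\alpha(\on{Sp}_{2g})=\frac{g(g+1)}2,\quad\alpha(G_2)=3,\quad\alpha(F_4)=9,\quad\alpha(E_8)=36.\]

\begin{TB}[\ref{bound}]
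Let $\rho:\gal(K)\to\on{GL}_n(\Qb_l)$ be $E$-rational, with geometric monodromy group $H$. Assume that $\rho$ is semisimple on $\gal(K\bar k)$. If the image of $\rho$ is torsion free, which can always be achieved by a finite extension of $K$, then
\[\ed_k\rho\le[E:\Q]\cdot\alpha(H)\le[E:\Q]\cdot\lfloor n^2/4\rfloor.\]
\end{TB}

The first inequality is an equality for Hilbert--Siegel modular varieties of any genus and degree, see Example \ref{hilbert}. In particular there is no bound in terms of $n$ alone. For the cohomology of a family of varieties, bounds of this kind come from the period map. In Theorem B no family is given, and none is known to exist.

\subsection{Local systems of large essential dimension}

For a representation $\rho$ of the fundamental group of a complex variety, the counterpart of $\ed$ is the Shafarevich dimension $\sh\rho$, recalled in \S\ref{shaf}. We show that it can be large for only one reason.

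\begin{TC}[\ref{dich}]
Let $V$ be a smooth, connected, quasi-projective complex variety and $G$ a simple adjoint group. Let $\rho:\pi_1(V)\to G(\C)$ be Zariski dense and quasi-unipotent at infinity. If $\sh\rho>\alpha(G)$, then on a finite étale cover of $V$ the representation $\rho$ is the pullback of a tautological representation along a morphism to a connected Shimura variety.
\end{TC}

The relative Fontaine--Mazur conjecture \cite{lz,pet} predicts that a semisimple $l$-adic local system which descends to a finitely generated field has geometric origin. Such local systems are quasi-unipotent at infinity. Hence the following settles the conjecture for adjoint local systems of types $A$, $B$, $C$ whose Shafarevich dimension exceeds $\alpha(G)$.

\begin{corollary*}[\ref{motivic}]
Let $\rho:\pi_1(V)\to G(\C)$ be Zariski dense and quasi-unipotent at infinity. If $G$ has type $A$, $B$ or $C$ and $\sh\rho>\alpha(G)$, then $\Ad\rho$ has geometric origin. If $G$ has type $G_2$, $F_4$ or $E_8$, then $\sh\rho$ is at most $3$, $9$ or $36$ respectively.
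\end{corollary*}

We do not prove the section conjecture itself. In particular, Theorem A does not produce an abelian variety.

\subsection{Earlier work and method}

For $G=\on{PGL}_2$ we have $\alpha(G)=1$, and Theorem C is, up to finite covers, the theorem of Corlette and Simpson \cite{cs}. In higher rank, Katzarkov \cite{kat}, Zuo \cite{zuo} and Jost--Zuo \cite{jz} obtained factorization theorems for non-rigid and for $p$-adically unbounded representations; see also \cite{cdy,bbt}. Those results lead to variations of Hodge structure, but they bound neither the Hodge level nor the dimension. We do not use them, nor harmonic maps to buildings.

The proof has three steps. In \S\ref{harm} we study the foliation along which the harmonic map of $\rho$ is constant. Either its leaves are algebraic, or they are recurrent, and recurrence makes the harmonic map homogeneous. The volume estimate for leaves follows an idea of Mok \cite{mok}. The passage from recurrence to transverse Killing fields goes back to Molino \cite{mol}. Claudon and Touzet \cite{ct} found Hermitian symmetric spaces in this way for Kähler foliations, and Touzet \cite{tou} found Shimura varieties in codimension one. The role of abelian subalgebras is familiar from Carlson and Toledo \cite{cat}.

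In \S\ref{integ} we prove integrality by the counting argument of Esnault and Groechenig \cite{eg}, extended to reductive groups in \cite{kp1}. Large Shafarevich dimension takes the place of cohomological rigidity.

Finally, we compare the Galois action on the traces of loops with the Galois action on the traces of Frobenius elements. For Shimura varieties, Klevdal and Patrikis \cite{kp2} prove a more precise compatibility; we give a short direct proof of the part we need. Frobenius trace fields of rigid local systems are also studied in \cite{kl}.

\section{Notations and preliminaries}

Varieties are smooth, quasi-projective and geometrically connected. The field $k$ is finitely generated over $\Q$, and we fix an embedding $k\s\C$. Replacing $k$ by its algebraic closure in $K$ does not change $\ed_k$, so we write $K=k(V)$ for a variety $V$. For a complex variety, $\pi_1$ is the topological fundamental group.

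A representation is \emph{quasi-unipotent at infinity} if the loops around the boundary components of a normal crossings compactification act with eigenvalues which are roots of unity. By Grothendieck's monodromy theorem, this holds for every $l$-adic local system on a variety over $k$.

\subsection{Shafarevich dimension}\label{shaf}

A \emph{fibration} of a complex variety $V$ is a smooth morphism $U\to B$, defined on a dense open subset of $V$, which is topologically locally trivial with connected fibres. Every subfield $\C\s L\s\C(V)$ which is algebraically closed in $\C(V)$ is the function field of the base of a fibration. If $Y$ is a fibre, the image of $\pi_1(Y)$ in $\pi_1(V)$ is normal.

For a homomorphism $\rho$ defined on $\pi_1(V)$, let $\sh\rho$ be the least value of $\dim B$ among the fibrations with $\rho(\pi_1(Y))$ finite. By a theorem of Kollár \cite[Theorem 3.6]{kol}, one of these fibrations contracts every subvariety through a very general point whose normalization has finite monodromy. Its base gives the smallest of the corresponding subfields. We will use the following consequences of this theorem and of the definition.
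\begin{itemize}
\item $\sh\rho$ does not change on dense open subsets and finite étale covers.
\item If $\ker\rho\s\ker\rho'$, then $\sh\rho'\le\sh\rho$.
\item $\sh(\rho_1\times\rho_2)\le\sh\rho_1+\sh\rho_2$.
\item If $\rho$ is pulled back from a variety $X$, then $\sh\rho\le\dim X$.
\end{itemize}

\begin{lemma}\label{edsh}
Let $V$ be a variety over $k$, and $\rho$ a continuous homomorphism from its étale fundamental group to a torsion free pro-finite group. The restriction of $\rho$ to $K=k(V)$ has essential dimension $\sh(\rho|_{\pi_1(V_\C)})$.
\end{lemma}
\begin{proof}
Let $k\s K_0\s K$ with $K_0$ algebraically closed in $K$. Then $\gal(K)\to\gal(K_0)$ is surjective with kernel $\gal(K\bar K_0)$. So $\rho$ descends to $K_0$ if and only if it is trivial on the fibres of the corresponding fibration. Since there is no torsion, trivial is the same as finite.

It remains to see that the smallest subfield of $\C(V)$ with finite monodromy on the fibres is defined over $k$. Finiteness of the monodromy can be read on étale fundamental groups, so this subfield is stable under $\aut(\C/k)$. The closure in $V_\C\times V_\C$ of the equivalence relation given by the fibration is then stable too. Hence it is defined over $k$, and so is the fibration.
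\end{proof}

\begin{lemma}\label{large}
Let $X$ be a complex variety whose universal cover is a bounded domain, and $\rho$ a faithful representation of $\pi_1(X)$. Then $\sh\rho=\dim X$.
\end{lemma}
\begin{proof}
A fibre with finite monodromy has a finite étale cover which lifts to the bounded domain. Bounded holomorphic functions on a variety are constant, so the fibre is a point.
\end{proof}

\subsection{Adjoint local systems}

From now on $G$ is a split simple adjoint group over $\Q$, with Lie algebra $\mf g$. A representation over an algebraically closed field of characteristic $0$ is \emph{of type $G$} if it is isomorphic to $\Ad\rho$ for some $\rho$ with Zariski dense image in $G$.

\begin{lemma}\label{type}
Let $\Pi$ be a group and $N\s\Pi$ a normal subgroup.
\begin{enumerate}[(i)]
\item A homomorphism $\rho:\Pi\to G$ is Zariski dense if and only if it has infinite image and $\Ad\rho$ is irreducible.
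\item A representation of type $G$ is either trivial or of type $G$ on $N$.
\item Two representations of type $G$ whose restrictions to $N$ are isomorphic and non-trivial are isomorphic.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), the Lie algebra of the closure of the image is a subrepresentation of $\mf g$. Part (ii) holds because $G$ has no proper non-trivial closed normal subgroup. For (iii), identify the two restrictions. By (ii) both representations take values in the closure of the image of $N$, which is a copy of $G$. The two images of an element of $\Pi$ induce the same automorphism of this group, whose centre is trivial.
\end{proof}

\subsection{Specialization and companions}\label{comp}

Let $\mc V$ be the complement of a relative normal crossings divisor in a smooth projective scheme over $\mc B$, with geometrically connected fibres. Assume that $\mc B$ is integral and smooth over $\Z$. Any variety in characteristic $0$ has such a \emph{good model}. For a closed point $s\in\mc B$ of characteristic $p$, the étale fundamental group of the geometric generic fibre surjects onto the tame fundamental group of $\mc V_{\bar s}$. This map respects the local monodromy at infinity, and is an isomorphism on prime-to-$p$ quotients. A lisse sheaf on $\mc V$, or on its restriction to a strict henselization of $\mc B$, has the same monodromy group on all geometric fibres. See \cite[Exposé XIII]{sga}.

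Let $Y$ be a variety over $\F_q$, let $l,l'\nmid q$, and let $\iota:\Qb_l\to\Qb_{l'}$ be a field isomorphism. An \emph{$\iota$-companion} of a lisse $\Qb_l$-sheaf is a lisse $\Qb_{l'}$-sheaf whose Frobenius polynomials are obtained by applying $\iota$. We use the following known facts.
\begin{enumerate}
\item[(C1)] An irreducible lisse sheaf with determinant of finite order has algebraic Frobenius traces, and has a unique $\iota$-companion, which is irreducible \cite{laf}, \cite[Theorem 1.1]{dr12}. By twisting, every irreducible lisse sheaf has a companion among Weil sheaves.
\item[(C2)] A companion of a sheaf of type $G$ is of type $G$ \cite[Theorem 1.4.1]{dr18}.
\item[(C3)] If a sheaf is tame and its local monodromies at infinity have eigenvalues in $\mu_h$, the same holds for its companions. This follows from \cite[Théorème 9.8]{de73} by restriction to curves; see \cite[\S3]{eg}.
\end{enumerate}
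A sheaf of type $G$ on $Y$ is also of type $G$ on $Y_{\bar\F_q}$, by Lemma \ref{type}(ii) and because $\gal(\F_q)$ is abelian.

\begin{lemma}\label{unip}
If a lisse sheaf on $Y$ is geometrically trivial, then its companions have unipotent geometric monodromy.
\end{lemma}
\begin{proof}
The sheaf is pulled back from $\F_q$. Applying $\iota$ to the eigenvalues of Frobenius gives a companion which is again pulled back from $\F_q$. By Chebotarev's theorem, any other $\iota$-companion has the same semisimplification.
\end{proof}

\section{Harmonic maps and recurrent leaves}\label{harm}

In this section $V$ is a complex variety of dimension $d$, with a normal crossings compactification $\bar V$. The homomorphism $\rho:\pi_1(V)\to G(\C)$ is Zariski dense and quasi-unipotent at infinity.

Let $H\s G(\C)$ be the real Zariski closure of the image, and $\mf h$ its Lie algebra. The complex subspaces $\mf h\cap i\mf h$ and $\mf h+i\mf h$ of $\mf g_\C$ are stable under $\rho$. Hence $\mf h$ is either $\mf g_\C$ or a real form of it. In both cases $\mf h$ is a simple real Lie algebra, and therefore an irreducible real representation of $\pi_1(V)$. If $H$ is not compact, we write $D$ for its symmetric space.

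\begin{theorem}\label{arch}
If $\sh\rho>\alpha(G)$, then $\mf h$ is a real form of $\mf g_\C$. Moreover, either $H$ is compact, or $D$ is Hermitian and there is an equivariant holomorphic map $\tilde V\to D$ for one of its two invariant complex structures.
\end{theorem}

There is nothing to prove if $H$ is compact, so we assume that it is not.

\subsection{The foliation}

By Jost--Zuo \cite{jz} and Mochizuki \cite{mo07}, there is an equivariant tame pluriharmonic map $u:\tilde V\to D$ of finite energy; see also \cite[\S10]{bbt}. It is real analytic. It splits the flat bundle with fibre $\mf h$ as $\mf k\oplus\mf p$, with $\mf p=u^*TD$. The flat connection is
\[\nabla+\on{ad}\theta+\on{ad}\bar\theta,\]
where $\nabla$ is a real connection preserving the splitting and $\theta=\partial u$ has values in $\mf p_\C$. We need three standard properties.
\begin{enumerate}
\item[(H1)] $d_\nabla\theta=0$, and the image of $\theta$ at each point is an abelian subalgebra. In particular $\theta$ is holomorphic with respect to $\nabla^{0,1}$.
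\item[(H2)] The Higgs bundle extends to a logarithmic Higgs bundle on $\bar V$ \cite{mo07}. Hence $\ker\theta\s T_V$ is algebraic.
\item[(H3)] $\theta$ is bounded with respect to a metric of Poincaré type on $V$. Indeed, quasi-unipotence makes the residues of $\theta$ nilpotent, and then this is Simpson's estimate \cite{sim,mo02}.
\end{enumerate}

Let $m$ be the generic rank of $\theta$. We have $m\ge1$, since $H$ fixes no point of $D$. If $\mf h$ is a real form, then $\mf p_\C\s\mf g_\C$. If $\mf h=\mf g_\C$, then $\mf h_\C\simeq\mf g_\C\times\mf g_\C$ and the first projection is injective on $\mf p_\C$. In both cases (H1) gives
\begin{equation}\label{rank}
m\le\alpha(G).
\end{equation}

On the Zariski open set $V^0$ where $\theta$ has rank $m$, the subbundle $\mc F=\ker\theta$ is integrable by (H1). Since $du=\theta+\bar\theta$, the map $u$ is constant along the lifts of the leaves. By a \emph{transversal} we mean a ball $T\s\C^m$ which is the base of a flow box of $\mc F$, together with a lift of the flow box to $\tilde V$. On the flow box, $u$ is the pullback of a map $u:T\to D$.

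Let $\eta$ be the $(1,1)$-form of the Hermitian form $|\theta|^2$. In a flow box it is the pullback of a real analytic Hermitian metric on $T$. If $\omega$ is a Kähler form on $\bar V$, then both $\eta$ and $\omega$ are bounded by a multiple of the Poincaré metric, which has finite volume. Thus
\begin{equation}\label{mass}
\int_V\eta^m\wedge\omega^{d-m}<\infty.
\end{equation}

A \emph{symmetry} of $T$ is a pair $(\varphi,h)$, where $\varphi$ is a biholomorphism between open subsets of $T$, $h\in H$, and $u\circ\varphi=h\circ u$. Such a $\varphi$ is an isometry for $\eta$. If $x,y\in T$ lie on the same leaf, holonomy along a path in the leaf gives a symmetry with $\varphi(x)=y$ and $h\in\rho(\pi_1(V))$. In the same way, the transverse measure $\eta^m$ is invariant under all holonomy maps.

We call a leaf \emph{recurrent} if it meets some compact subset of some transversal in infinitely many points.

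\subsection{The case without recurrent leaves}

\begin{proposition}\label{closed}
If no leaf is recurrent, then $\sh\rho\le m$.
\end{proposition}
\begin{proof}
We may assume $m<d$. By hypothesis every leaf is a closed submanifold of $V^0$. Let $T'$ be a compact ball in a transversal. For $x\in T'$, let $L_x$ be the leaf through $x$, and $n(x)$ the finite cardinality of $L_x\cap T'$. Since $\eta^m$ is invariant under holonomy, Fubini's theorem gives
\[\int_{T'}\frac1{n(x)}\Big(\int_{L_x}\omega^{d-m}\Big)\,\eta^m(x)=\int_{\bigcup_xL_x}\eta^m\wedge\omega^{d-m}.\]
The right hand side is finite by \eqref{mass}, so $L_x$ has finite volume for almost all $x\in T'$. By Bishop's extension theorem \cite{bis}, the closure of such a leaf in $\bar V$ is analytic, hence algebraic.

By (H2), tangency to $\mc F$ is an algebraic condition on the Chow varieties of $\bar V$. So the algebraic leaves form countably many algebraic families. They cover a set of positive measure, hence one of the families is dominant. Only one leaf passes through a general point, so the leaves in this family are the fibres of a fibration with base of dimension $m$.

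Let $Y$ be a fibre. The group $\rho(\pi_1(Y))$ fixes a point of $D$ and is normal in $\rho(\pi_1(V))$. Its real Zariski closure is therefore a compact normal subgroup of $H$. Since $\mf h$ is simple and not compact, this subgroup is finite.
\end{proof}

\subsection{The case with a recurrent leaf}

An \emph{infinitesimal symmetry} on a connected open subset of $T$ is a pair $(\xi,Z)$, where $\xi$ is a holomorphic vector field, $Z\in\mf h$, and
\begin{equation}\label{inf}
du(\xi+\bar\xi)=Z\circ u.
\end{equation}
On the right, $Z$ is regarded as a vector field on $D$.

\begin{lemma}\label{exists}
If some leaf is recurrent, there is a non-zero infinitesimal symmetry.
\end{lemma}
\begin{proof}
Let $x,y_1,y_2,\dots$ be distinct points of one leaf in a compact set $T'\s T$. Let $(\varphi_n,h_n)$ be symmetries with $\varphi_n(x)=y_n$. Choose $r>0$ smaller than the injectivity radius of $(T,\eta)$ at all points of $T'$. Near $x$ we have
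\begin{equation}\label{exp}
\varphi_n=\exp_{y_n}\circ\,d_x\varphi_n\circ\exp_x^{-1}.
\end{equation}
This formula extends $\varphi_n$ to a real analytic diffeomorphism $B(x,r)\to B(y_n,r)$. By analytic continuation, the extension is holomorphic and satisfies $u\circ\varphi_n=h_n\circ u$.

The group $H$ acts properly on $D$, and the $d_x\varphi_n$ are isometries. After passing to a subsequence, $y_n$, $d_x\varphi_n$ and $h_n$ converge. For $n$ large put
\[\psi_n=\varphi_{n+1}^{-1}\circ\varphi_n,\qquad h_{n+1}^{-1}h_n=\exp Z_n\quad\text{with }Z_n\to0.\]
The pairs $(\psi_n,\exp Z_n)$ are symmetries on $B(x,r/2)$. They converge to the identity, and $\psi_n(x)\ne x$. Using the coordinates of $T\s\C^m$, set
\[\epsilon_n=|\psi_n(x)-x|+|d_x\psi_n-\on{id}|+|Z_n|>0.\]
The analogue of \eqref{exp} for $\psi_n$ expresses it as a smooth function of its $1$-jet at $x$. Hence $|\psi_n-\on{id}|\le C\epsilon_n$ on a fixed ball around $x$. By Montel's theorem, along a subsequence $(\psi_n-\on{id})/\epsilon_n$ converges to a holomorphic vector field $\xi$, and $Z_n/\epsilon_n$ converges to some $Z$. The choice of $\epsilon_n$ ensures that $(\xi,Z)\neq0$. The first order term of $u\circ\psi_n=\exp(Z_n)\circ u$ is \eqref{inf}.
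\end{proof}

\begin{lemma}\label{all}
If there is a non-zero infinitesimal symmetry, then on every transversal each $Z\in\mf h$ belongs to an infinitesimal symmetry $(\xi_Z,Z)$.
\end{lemma}
\begin{proof}
The flow of an infinitesimal symmetry consists of symmetries, so $\xi+\bar\xi$ is a Killing field for $\eta$. By Nomizu's theorem \cite{nom}, a germ of Killing field on a simply connected real analytic Riemannian manifold extends to the whole manifold. Holomorphy and \eqref{inf} persist by analytic continuation. Therefore the germs of infinitesimal symmetries form a local system $\mc S$ on $V^0$, and $(\xi,Z)\mapsto Z$ is a morphism from $\mc S$ to the local system $\mf h$. The latter is irreducible, as $\pi_1(V^0)$ surjects onto $\pi_1(V)$. So it suffices to prove that this morphism is injective.

Suppose that $(\xi,0)$ is an infinitesimal symmetry with $\xi\ne0$, and put $v=\theta(\xi)$. This section of $\mf p_\C$ is non-zero because $\theta$ is injective on the transversal, and $\bar v=-v$ by \eqref{inf}. By (H1) we have $\nabla^{0,1}v=0$ and $[\theta,v]=0$. Conjugating, we get $\nabla^{1,0}v=0$ and $[\bar\theta,v]=0$. Hence $iv$ is a non-zero flat section of $\mf h$ which lies in $\mf p$ at every point.

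Since $\mf p$ is a real analytic subbundle, the flat sections with this property form a local subsystem of $\mf h$. It is non-zero, and it is proper because $\mf p\ne\mf h$. This contradicts irreducibility.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arch}]
By \eqref{rank} and Proposition \ref{closed}, some leaf is recurrent. By Lemmas \ref{exists} and \ref{all}, the map $u:T\to D$ is a submersion.

Fix $y\in T$, and let $\mf a\s\mf p_\C$ be the image of $\theta$ at $y$. Surjectivity of $du$ means that $\mf a+\bar{\mf a}=\mf p_\C$. Both summands are abelian, so $\mf a\cap\bar{\mf a}$ commutes with $\mf p_\C$. As $\mf p_\C$ generates the semisimple algebra $\mf h_\C$, we get $\mf a\cap\bar{\mf a}=0$. Thus $\dim_\R D=2m$, and $u:T\to D$ is a local diffeomorphism.

Let $Z$ lie in the fibre of $\mf k$ at $y$. Then $\xi_Z$ vanishes at $y$. Its linear part at $y$ is complex linear, and corresponds under $du$ to the isotropy action of $Z$ on $\mf p$. Hence the decomposition $\mf p_\C=\mf a\oplus\bar{\mf a}$ is stable under $\mf k$. An irreducible symmetric space whose complexified isotropy representation is reducible is Hermitian, and the two summands are $\mf p^+$ and $\mf p^-$. In particular $\mf h\ne\mf g_\C$.

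By continuity, for one of the two invariant complex structures of $D$ we have $\mf a=\mf p^+$ at every point of $T$. So $u$ is holomorphic on a flow box. Being real analytic, it is holomorphic on $\tilde V$.
\end{proof}

\begin{corollary}\label{real}
If $\sh\rho>\alpha(G)$, the traces of $\Ad\rho$ are totally real algebraic numbers.
\end{corollary}
\begin{proof}
For $\tau\in\aut(\C)$, the representation $\tau\circ\rho$ is Zariski dense, quasi-unipotent at infinity, and has the same kernel as $\rho$. By Theorem \ref{arch} it preserves a real form of $\mf g_\C$, so its adjoint traces are real. A complex number all of whose conjugates are real is algebraic and totally real.
\end{proof}

\section{Integrality and Frobenius traces}\label{integ}

Fix a complex variety $V$, a normal crossings compactification, and an integer $h\ge1$. We say that a local system has \emph{index $h$} if its local monodromies at infinity have eigenvalues in $\mu_h$. Let $S=S(V,G,h)$ be the set of isomorphism classes of complex local systems $\V$ of type $G$ and index $h$ with $\sh\V>\alpha(G)$.

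\subsection{Finiteness}

\begin{lemma}\label{finite}
The set $S$ is finite. There are fibres $Y_1,\dots,Y_r$ of fibrations of $V$ such that a local system of type $G$ and index $h$ belongs to $S$ if and only if it is non-trivial on every $Y_j$.
\end{lemma}
\begin{proof}
The homomorphisms $\rho:\pi_1(V)\to G$ with $\Ad\rho$ of index $h$ form a scheme of finite type over $\Qb$. Let $C$ be an irreducible component containing a Zariski dense complex representation. Let $\rho_C\in C(\C)$ lie over the generic point. Then $\ker\rho_C\s\ker\rho$ for all $\rho\in C(\C)$. Since irreducibility is an open condition, Lemma \ref{type}(i) shows that $\rho_C$ is Zariski dense.

If $\sh\rho_C>\alpha(G)$, the traces of $\Ad\rho_C$ are algebraic by Corollary \ref{real}. The trace functions are then constant on $C$, so $\Ad\rho\simeq\Ad\rho_C$ for every Zariski dense $\rho\in C(\C)$. Such a component contributes exactly one element of $S$.

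If $\sh\rho_C\le\alpha(G)$, then by Lemma \ref{type}(ii) $\rho_C$ is trivial on a fibre $Y_C$ of a fibration with base of dimension at most $\alpha(G)$. Every $\rho\in C(\C)$ is trivial on $Y_C$, and no element of $S$ is. We take these $Y_C$ as the $Y_j$.
\end{proof}

By Corollary \ref{real} the elements of $S$ are defined over $\Qb$, and $\gal(\Q)$ permutes them. We write $S_l$ for the resulting set of representations of $\pi_1(V)$ over $\Qb_l$. As a set, it does not depend on the embedding $\Qb\to\Qb_l$.

\subsection{Reduction modulo $p$}

\begin{proposition}\label{integral}
\begin{enumerate}[(i)]
\item The traces of the elements of $S$ are algebraic integers.
\item Let $\mc V\to\on{Spec}A$ be a good model of $V$ over a sufficiently large finitely generated ring $A\s\C$. Let $s$ be a closed point of $\on{Spec}A$, of characteristic $p$. There is a finite extension $\F_q$ of $k(s)$ with the following property. For all $l\ne p$, every $\V\in S_l$ specializes to $\mc V_{\bar s}$ and extends to a unique lisse sheaf $\V^{\rm ar}$ of type $G$ on $\mc V_{\F_q}$. The class of all these sheaves is stable under taking companions.
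\end{enumerate}
\end{proposition}
\begin{proof}
Since $S$ is finite and $\pi_1(V)$ is finitely generated, there is an integer $M$ such that all elements of $S$ are defined over $\mc O_L[1/M]$ for one number field $L$. Fix a prime $l_0\nmid M$. The elements of $S_{l_0}$ are lisse sheaves whose monodromy groups have open pro-$l_0$ subgroups. Enlarge $A$ so that $Mhl_0$ and the indices of these subgroups are invertible, and so that the $Y_j$ of Lemma \ref{finite} have good models $\mc Y_j$ mapping to $\mc V$.

For $l\ne p$, let $T_l$ be the set of isomorphism classes of tame lisse $\Qb_l$-sheaves on $\mc V_{\bar s}$ which are of type $G$, have index $h$, and are non-trivial on every $\mc Y_{j,\bar s}$. By \S\ref{comp} and Lemma \ref{finite}, pullback along specialization gives an injection
\[T_l\hookrightarrow S_l.\]
For $l=l_0$ this is a bijection, since the monodromy groups have order prime to $p$.

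{\bf Step 1. Descent to a finite field.} Frobenius permutes the finite set $T_{l_0}$. So over some $\F_q$ it fixes every element $\V$. An operator realizing the isomorphism between $\V$ and its Frobenius pullback normalizes the monodromy group $G$. By Schur's lemma, it is a scalar multiple of an automorphism of $\mf g$. After enlarging $q$ and rescaling, we may take it in $G$. We get an irreducible Weil sheaf with trivial determinant, which is therefore a lisse sheaf \cite[1.3.14]{de80}. It is of type $G$, and it is the only extension of type $G$ by Lemma \ref{type}(iii).

{\bf Step 2. Counting.} Let $l\neq p$, and fix $\iota:\Qb_{l_0}\simeq\Qb_l$. For $\V\in T_{l_0}$, let $\V'$ be the $\iota$-companion of $\V^{\rm ar}$. It is of type $G$ by (C2), and it is tame of index $h$ by (C3). If $\V'$ were trivial on some $\mc Y_{j,\bar s}$, then $\V$ would be unipotent on $Y_j$ by Lemma \ref{unip}. This is impossible, because $\V$ is of type $G$ on $Y_j$ by Lemma \ref{type}(ii). So $\V'$ gives an element of $T_l$.

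The resulting map $T_{l_0}\to T_l$ is injective. Indeed, two companions which are geometrically isomorphic are isomorphic by Lemma \ref{type}(iii), and then the original sheaves have the same Frobenius polynomials. Therefore
\[|S|=|T_{l_0}|\le|T_l|\le|S|.\]
Hence $T_l=S_l$, and the sheaves $\V^{\rm ar}$ with $\V\in S_l$ exist and are exactly the $\iota$-companions of those coming from $S_{l_0}$. As $l$ and $\iota$ were arbitrary, this proves (ii).

In particular, for $l\ne p$ the elements of $S_l$ are lisse sheaves, so their traces are $l$-adic integers. For $l=p$ the same holds because $p\nmid M$. This proves (i).
\end{proof}

Fix $s$ and $q$ as in Proposition \ref{integral}. An embedding $\lambda:\Qb\to\Qb_l$ with $l\neq p$ attaches to $\V\in S$ the Frobenius trace function of $(\V\otimes_\lambda\Qb_l)^{\rm ar}$, which we regard as $\Qb$-valued through $\lambda$. By stability under companions, the set $\mc T$ of these functions does not depend on $\lambda$, and $\gal(\Q)$ acts on it. We obtain bijections
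\[b_\lambda:S\to\mc T.\]
It is not clear that they are Galois equivariant, but the following is enough.

\begin{corollary}\label{orbits}
The group $\gal(\Q)$ has the same number of orbits on $S$ and on $\mc T$.
\end{corollary}
\begin{proof}
An element $\delta\in\gal(\Qb_l/\Q_l)$ is continuous. Applying it to the matrix coefficients of $\V^{\rm ar}$ thus gives a lisse sheaf of type $G$ which extends $\delta\V$. By uniqueness this sheaf is $(\delta\V)^{\rm ar}$. So $b_\lambda$ is equivariant for the decomposition group of $\lambda$.

The action on $S\sqcup\mc T$ factors through the Galois group of a number field. By Chebotarev's theorem, each element of this finite group lies in the decomposition group of some $\lambda\nmid p$. Hence it has as many fixed points on $S$ as on $\mc T$. We conclude by Burnside's formula.
\end{proof}

\section{Local systems of large essential dimension}

Let $F$ be a totally real field and $\mathbf G$ an $F$-form of $G$ which is compact or Hermitian at each real place. For each non-compact place $\sigma$, choose an invariant complex structure on the symmetric space $D_\sigma$. Let $\Lambda\s\mathbf G(F)$ be a torsion free arithmetic subgroup lying in the identity component at each place. Then
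\[X=\Lambda\backslash\prod_\sigma D_\sigma\]
is a variety by the theorem of Baily and Borel. We call it a connected Shimura variety, without requiring $\Lambda$ to be a congruence subgroup. Its \emph{tautological} representations are the inclusions $\Lambda\s\mathbf G_\sigma(\C)$, for all embeddings $\sigma:F\to\C$. We write $\W_\sigma$ for their adjoint local systems.

\begin{theorem}\label{dich}
Let $V$ be a complex variety, and $\rho:\pi_1(V)\to G(\C)$ a Zariski dense homomorphism, quasi-unipotent at infinity, with $\sh\rho>\alpha(G)$. Let $F$ be the field generated by the traces of $\Ad\rho$.

There are $\mathbf G/F$ and $X$ as above, a finite étale cover $V'\to V$, and a morphism $f:V'\to X$ such that $\rho|_{V'}$ is the pullback of a tautological representation. The local systems $f^*\W_\sigma$ are pairwise non-isomorphic, $\mathbf G$ has at least two non-compact places, and
\[\sh\rho\le\dim X\le[F:\Q]\cdot\alpha(G).\]
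\end{theorem}
\begin{proof}
By Corollary \ref{real} and finite generation of $\pi_1(V)$, the field $F$ is a totally real number field. By Vinberg's theorem \cite{vin}, $\rho$ takes values in $\mathbf G(F)$ for an $F$-form $\mathbf G$ of $G$. The representation $\Ad\rho$ is absolutely irreducible, and it has integral traces by Proposition \ref{integral}. So it preserves an $\mc O_F$-lattice, and the image of $\rho$ lies in an arithmetic subgroup.

For each $\sigma:F\to\R$, the conjugate $\rho^\sigma$ satisfies the hypotheses of Theorem \ref{arch}. Its real Zariski closure has the Lie algebra of $\mathbf G_\sigma(\R)$. Hence $\mathbf G_\sigma$ is compact or Hermitian, and in the second case we get an equivariant holomorphic map $\tilde V\to D_\sigma$.

Choose $\Lambda$ as above, normal and of finite index in our arithmetic group. Let $V'\to V$ be the Galois cover given by $\rho^{-1}(\Lambda)$. The product of the equivariant maps descends to a holomorphic map $f:V'\to X$, which is algebraic by Borel's theorem \cite{bor}. The $\Ad\rho^\sigma$ have different traces, and they remain non-isomorphic on $V'$ by Lemma \ref{type}(iii).

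Finally $\sh\rho\le\dim X=\sum_\sigma\dim D_\sigma$. We have $\dim D_\sigma\le\alpha(G)$ because $\mf p^+$ is abelian. As $\sh\rho>\alpha(G)$, the sum has at least two terms.
\end{proof}

\begin{corollary}\label{motivic}
Let $\rho:\pi_1(V)\to G(\C)$ be Zariski dense and quasi-unipotent at infinity, with $\sh\rho>\alpha(G)$. Then $G$ is not of type $G_2$, $F_4$ or $E_8$. If $G$ has type $A$, $B$ or $C$, there is an abelian scheme $a:\mc A\to V'$ over a finite étale cover such that $\Ad\rho|_{V'}$ is a direct summand of $\on{End}(R^1a_*\C)$.
\end{corollary}
\begin{proof}
The three exceptional groups have no Hermitian real form. In types $A$, $B$ and $C$ the Shimura datum is of abelian type \cite[2.3.8--2.3.10]{de79}. So a finite cover of $X$ carries an abelian scheme, given by a representation of a central cover of $\on{Res}_{F/\Q}\mathbf G$ which is faithful on the Lie algebra. This Lie algebra is a direct summand of the endomorphisms of the representation.
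\end{proof}

\begin{proposition}\label{transitive}
Let $X$ be as in Theorem \ref{dich}. For a suitable $h$ we have $S(X,G,h)=\{\W_\sigma\}_\sigma$. On a fibre over a finite field as in Proposition \ref{integral}, the $[F:\Q]$ sheaves $\W^{\rm ar}$ with $\W\in S(X,G,h)_l$ are all companions of each other.
\end{proposition}
\begin{proof}
The sum of the $\W_\sigma$ underlies a polarized integral variation of Hodge structure. By Borel's monodromy theorem, it has index $h$ for some $h$. By Lemma \ref{large}, $\sh\W_\sigma=\dim X>\alpha(G)$. So the $\W_\sigma$ belong to $S(X,G,h)$.

Since $\mathbf G$ has two non-compact places, $\Lambda$ is an irreducible lattice of real rank at least $2$. By Margulis' superrigidity theorem \cite[Chapter VIII, \S3]{mar}, every Zariski dense homomorphism from $\Lambda$ to a simple adjoint complex group is tautological, up to an isomorphism of the target. Hence there are no other elements.

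The group $\gal(\Q)$ permutes the $\W_\sigma$ transitively. By Corollary \ref{orbits} it also permutes their Frobenius trace functions transitively.
\end{proof}

\section{Essential dimension of compatible systems}

\subsection{One prime}

\begin{theorem}\label{bound}
Let $\rho:\gal(K)\to\on{GL}_n(\Qb_l)$ be $E$-rational and semisimple on $\gal(K\bar k)$, with geometric monodromy group $H$. Then $H^0$ is semisimple. If the image of $\rho$ is torsion free, then
\[\ed_k\rho\le[E:\Q]\cdot\alpha(H).\]
\end{theorem}
\begin{proof}
Choose a variety $V$ with $k(V)=K$ on which $\rho$ is unramified. By \S\ref{comp}, $H$ is also the geometric monodromy group on a closed fibre of a good model. It is reductive, so $H^0$ is semisimple by \cite[1.3.9]{de80}.

By Lemma \ref{edsh} it is enough to bound $\sh\rho$. For this we may pass to finite extensions of $K$. So assume that $H$ and the Zariski closure of the whole image of $\rho$ are connected. Write $H^{\rm ad}=\prod_{i\in I}G_i$ with $G_i$ simple. The Lie algebra of $G_i$ defines a lisse subsheaf $\V_i\s\on{End}(\rho)$, which is of type $G_i$ both arithmetically and geometrically. Since $H$ has finite centre,
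\[\sh\rho=\sh\Big(\bigoplus_i\V_i\Big).\]
We fix an isomorphism $\Qb_l\simeq\C$ in order to view the $\V_i$ as complex local systems on $V_\C$.

Partition $I$ into blocks as follows. An index with $\sh\V_i\le\alpha(G_i)$ is a block by itself. Two of the other indices are in the same block if the complex local systems are conjugate under $\aut(\C)$. Since $\sh$ is subadditive and $\alpha$ is additive, it suffices to prove
\begin{equation}\label{block}
\sh\Big(\bigoplus_{j\in J}\V_j\Big)\le[E:\Q]\cdot|J|\cdot\alpha(G_i)
\end{equation}
for each block $J$, where $i\in J$. This is clear for blocks of the first kind.

Let $J$ be of the second kind. Apply Theorem \ref{dich} to $\V_i$. Finite étale covers of $V_\C$ are defined over $\bar k$, so after a further finite extension we have a morphism $f:V_\C\to X$. By Lemma \ref{type}(iii), this extension does not change the blocks. All the $\V_j$ with $j\in J$ are pulled back from $X$, so the left hand side of \eqref{block} is at most $[F:\Q]\cdot\alpha(G_i)$. It remains to prove the following.

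{\bf Claim:} $|J|\ge[F:\Q]/[E:\Q]$.

Spread out $V$, $\rho$, $X$ and $f$ over a large finitely generated subring of $\C$ in which $l$ is invertible. Take a finite field $\F_q$ as in Proposition \ref{integral} for $X$. We get $f:\mc V_{\F_q}\to\mc X_{\F_q}$. The restriction $\rho_q$ of $\rho$ to $\mc V_{\F_q}$ has geometric monodromy group $H$, and Frobenius polynomials in $E[t]$. Geometrically $\V_i=f^*\W$ for a tautological $\W$. By Lemma \ref{type}(iii), we have $\V_i=f^*\W^{\rm ar}$ on $\mc V_{\F_q}$.

Let $\tau\in\aut(\Qb_l/E)$. The $\tau$-companion of $\W^{\rm ar}$ is $\W_\tau^{\rm ar}$ for another tautological local system $\W_\tau$. Hence the $\tau$-companion of $\V_i$ is $f^*\W_\tau^{\rm ar}$.

The sum of the $\tau$-companions of the irreducible constituents of $\on{End}(\rho_q)$ has the same Frobenius polynomials as $\on{End}(\rho_q)$, because $\tau$ fixes $E$. So $f^*\W_\tau^{\rm ar}$ is again a constituent of $\on{End}(\rho_q)$. Geometrically it is a representation of $H$ of type $G_i$. Such a representation is the adjoint representation of one of the simple factors of $H^{\rm ad}$. Thus $f^*\W_\tau\simeq\V_j$ for some $j$, and $j\in J$ because the tautological local systems are conjugate.

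By Proposition \ref{transitive}, $\aut(\Qb_l)$ acts transitively, through companions, on the $[F:\Q]$ tautological sheaves. The subgroup $\aut(\Qb_l/E)$ has index $[E:\Q]$. So its orbits have at least $[F:\Q]/[E:\Q]$ elements. Distinct tautological local systems have non-isomorphic pullbacks by Theorem \ref{dich}, and the claim follows.
\end{proof}

\begin{example}\label{hilbert}
Let $F$ be a totally real field of degree $e$. Let $X$ be a geometric component, defined over a number field $k$, of a Hilbert--Siegel modular variety for $\on{Sp}_{2g}/F$ with full level $l^2$. Let $\lambda\mid l$ be a prime of $F$, and $\rho$ the $\lambda$-adic Tate module of the universal abelian scheme.

The representation $\rho$ has rank $2g$ and torsion free image, and it is $F$-rational with $H=\on{Sp}_{2g}$. It is faithful on $\pi_1(X_\C)$. By Lemmas \ref{edsh} and \ref{large},
\[\ed_k\rho=\dim X=e\cdot\frac{g(g+1)}2=[F:\Q]\cdot\alpha(H).\]
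Taking $g=1$ and fields in which $l$ splits completely, we get pure representations with values in $\on{GL}_2(\Z_l)$ and arbitrarily large essential dimension.
\end{example}

\begin{remark}
Semisimplicity cannot be omitted. By \cite[Theorem B]{bre} there are $\Z_l(1)$-torsors of arbitrarily large essential dimension over finitely generated fields. They give $\Q$-rational extensions of $\Z_l$ by $\Z_l(1)$.
\end{remark}

\subsection{All primes}

\begin{theorem}\label{siegel}
Let $\rho:\gal(K)\to\on{GSp}_{2g}(\hat\Z)$ be a compatible system of weight one, trivial modulo some $N\ge3$. Then $\ed_k\rho\le g(g+1)/2$. Equality holds for the Tate module of the generic point of $\mc A_{g,N}$ over any $k$ containing $\mu_N$.
\end{theorem}
\begin{proof}
Each $\rho_l$ is pure. By Deligne's theorem \cite[3.4.1(iii)]{de80} on a closed fibre, together with \S\ref{comp}, it is semisimple on $\gal(K\bar k)$.

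Choose an odd prime $l_0$ dividing $N$, or $l_0=2$ if $N$ is a power of $2$. The image of $\rho_{l_0}$ is torsion free. Its connected geometric monodromy group is semisimple, hence contained in $\on{Sp}_{2g}$. By Theorem \ref{bound} with $E=\Q$, the representation $\rho_{l_0}$ is trivial on $\gal(K\bar K_0)$ for a subfield $k\s K_0\s K$, algebraically closed in $K$, with
\[\on{trdeg}(K_0/k)\le\alpha(\on{Sp}_{2g})=\frac{g(g+1)}2.\]

We show that the same field works for every prime $l$. Choose a variety over $K_0$ with function field $K$, and a good model of it on which $\rho_{l_0}$ and $\rho_l$ are lisse and compatible. On a closed fibre, $\rho_{l_0}$ is geometrically trivial. So $\rho_l$ is geometrically unipotent there by Lemma \ref{unip}. By \S\ref{comp}, the group $\rho_l(\gal(K\bar K_0))$ is unipotent. It is normal in $\rho_l(\gal(K\bar k))$, which acts semisimply, so it is trivial. Hence $\rho$ descends to $K_0$.

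For the generic point of $\mc A_{g,N}$, the component $\rho_{l_0}$ alone has essential dimension $g(g+1)/2$ by Lemmas \ref{edsh} and \ref{large}.
\end{proof}

\end{document}
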